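# The first ultraviolet renormalon exists in the four-dimensional O(N) model for all large N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalized perturbation series of massive O(N)-symmetric $\phi^4$ theory in four dimensions diverges for every sufficiently large finite $N$. The Borel transform of the four-point function has radius of convergence exactly $2/\beta_0$, and it has a branch point at $2/\beta_0$. This is the renormalon predicted by 't Hooft. All Feynman graphs are included. The proof transfers Bellon and Clavier's Borel-plane treatment of a truncated Schwinger–Dyson equation to the exact Wilson–Polchinski equation.

## 1. Introduction

### 1.1 The problem and previous results

Consider an $N$-component field on Euclidean $\mathbb R^4$ with action

$$\int \tfrac12(\partial\phi)^2+\tfrac12m^2\phi^2+\tfrac{\lambda}{4!}(\phi^2)^2,\qquad m>0 .$$

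We renormalize by subtraction at zero momentum (BPHZ). The one-particle irreducible (1PI) functions, labelled by their O(N) indices, then satisfy

$$\Gamma_{11}(p)=m^2+p^2+O(p^4),\qquad 3\Gamma_{1122}(0,0,0,0)=\lambda .$$

The one-loop coefficient of the beta function is $\beta_0=(N+8)/48\pi^2$.

Certain individual graphs grow like $n!$ at order $n$. This led 't Hooft [2] and Parisi [3] to predict a singularity of the Borel transform at $2/\beta_0$, the first ultraviolet renormalon. The rigorous results on the full series have been upper bounds on its coefficients.

- De Calan and Rivasseau [4] proved that the Borel transform has a positive radius of convergence. Keller [5] and Kopper [6] gave proofs by flow equations.
- David, Feldman and Rivasseau [7], using [8], proved that the radius is **at least** $2/\beta_0$. This is the best previous result on the radius.

Renormalized amplitudes have both signs, so a lower bound must exclude cancellations. Kopper [6] records that divergence had never been proved in four dimensions. Rivasseau lists "proving for instance that renormalons do exist" among the open problems of constructive field theory [9, §2.1.3].

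Renormalons are visible at fixed orders in $1/N$ [10], but this does not exclude cancellation at fixed $N$. Suslov has argued that they are absent from the full theory [11]. Recent work still treats them as proposed [12], and tests for them numerically in the minimal-subtraction renormalization group functions [13].

### 1.2 New results

Write

$$3\Gamma_{1122}(p,-p,0,0)=\sum_{n\ge1}c_n\lambda^n,\qquad B(t)=\sum_{n\ge1}\frac{c_n\,t^{n-1}}{(n-1)!}.$$

**Theorem 1.** For every $P>0$ there is an $N_0$ such that the following holds for all integers $N\ge N_0$ and all $0<|p|\le Pm$. The series $B$ has radius of convergence exactly $2/\beta_0$ and a branch point at $t=2/\beta_0$. In particular

$$\limsup_{n\to\infty}\Big|\frac{c_n}{n!}\Big|^{1/n}=\frac{N+8}{96\pi^2},$$

and the perturbation series diverges for every $\lambda\ne0$. For fixed $\beta_0t/2\in(1,5/4)$,

$$B(t+i0)-B(t-i0)=-\frac{4\pi i}{e^2}\,\frac{p^2}{m^2N}\,\big(1+O(1/N)\big).$$

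Theorem 1 rests on a continuation theorem for all Green functions. Put

$$\varepsilon=1/N,\qquad g=N\lambda/24,\qquad b=\frac{1+8\varepsilon}{4\pi^2},\qquad y=bg=\beta_0\lambda/2 .$$

With $\int_q=\int d^4q/(2\pi)^4$, we write O(N)-invariant functionals as

$$V(\phi)=\sum_{k\ge1}N^{1-k}\int_{p_1,\dots,p_{2k}}(2\pi)^4\delta\Big(\sum p_i\Big)\,V_k(p)\prod_{i=1}^k\phi(p_{2i-1})\cdot\phi(p_{2i}).\tag{1}$$

Let $\mathcal S_k$ be the kernels of the generating functional of connected BPHZ functions. They are series in $g$ with coefficients polynomial in $\varepsilon$. We regard them as series in $y$, defined for small complex $\varepsilon$.

The Borel transform of $f=\sum_{n\ge0}f_ny^n$ is $\hat f(\xi)=\sum_{n\ge1}f_n\xi^{n-1}/(n-1)!$. Let $\Delta_r=\{|\xi|<r\}$.

For $r<1$, an **$r$-window** is a convex open set $H$ of diameter less than $r$ that meets $\Delta_r$ and whose closure lies in $\Delta_{3/2}\setminus\{-1,0,1\}$. A series is **admissible** if its Borel transform extends holomorphically to $\Delta_{7/8}\cup H$ for every $\frac78$-window $H$. When there are complex parameters, we require joint holomorphy.

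**Theorem 2.** There is an $\varepsilon_0>0$ such that every $\mathcal S_k$ is admissible for $|\varepsilon|<\varepsilon_0$, as a series with values in the $C^2$ functions on any closed ball of momenta.

So the Borel transforms continue through the circle of [7], except possibly at $\xi=\pm1$. Their $1/N$ expansions converge, even beyond the renormalon.

**Corollary 3.** Fix $k$ and the momenta. If some coefficient of the $\varepsilon$-expansion of $\hat{\mathcal S}_k$ is singular at $\xi=1$, then $\hat{\mathcal S}_k$ is singular there for all but finitely many $N$.

We do not compute $N_0$, and small $N$, including $N=1$, remains open. We also do not determine the exponent of the singularity.

### 1.3 Method

Bellon and Clavier [1] study a truncated equation of the Wess–Zumino model. In the Borel plane their renormalization group operator becomes multiplication by $\xi$, up to convolutions. Green functions become superpositions of powers of the momentum. Loop integrals then become Mellin transforms, whose poles locate the singularities.

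We apply this mechanism to the untruncated hierarchy of flow equations, where the Mellin transform is the operator (7) below. The main new estimate, Proposition 7, controls the whole hierarchy for a range of $\varepsilon$ that does not shrink as $\xi$ approaches a pole.

We also use Wieczerkowski's description of the renormalized trajectory as an invariant curve [14], and the continuation of convolution equations by linear steps, familiar from resurgence theory [15]. As I recall, the suggestion to try large $N$ first appears in [16].

Two standard results are quoted: Polchinski's equation (§2) and the theorem on finite renormalizations (§6).

**Conventions.** Throughout, $|\varepsilon|\le1/10$. Constants $C,K$ may change from line to line. They are independent of $\varepsilon$ and of the indices $n,j,k$. In §§3–6 the expansion variable is an auxiliary coupling $a$, and $T=a^2\partial_a$. We have $\widehat{Tf}=\xi\hat f$, and $\widehat{fh}=\hat f*\hat h$ for series without constant term.

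## 2. The flow equation and its Mellin transform

Let $\mathbb P_k=\{p\in(\mathbb R^4)^{2k}:\sum p_i=0\}$, with norm $|p|=\sum|p_i|$. Let Sym denote the average over the permutations that preserve the pairing in (1). Let $E_k$ be the Banach space of $C^6$ functions on $\mathbb P_k$, invariant under these permutations and under O(4), with

$$\|f\|=\max_{0\le i\le6}\ \sup_p\ e^{-|p|}\,\|d^if(p)\|<\infty .$$

For a rotation-invariant function $c(q)$, define

$$(L_cV)_k=(k+1)\,\mathrm{Sym}\int_qc(q)\big[V_{k+1}(p_1,\dots,p_{2k},q,-q)+2k\varepsilon\,V_{k+1}(p_1,\dots,p_{2k-1},q,-q,p_{2k})\big],$$

$$Q_c(V,V')_k=-2\sum_{k_1+k_2=k+1}k_1k_2\,\mathrm{Sym}\big[V_{k_1}(p_1,\dots,p_{2k_1-1},q)\,c(q)\,V'_{k_2}(-q,p_{2k_1},\dots,p_{2k})\big].$$

In the second formula $q$ is fixed by momentum conservation. These are the kernels of $\frac12\langle\delta_\phi,c\,\delta_\phi\rangle V$ and $-\frac12\langle\delta_\phi V,c\,\delta_\phi V'\rangle$. Indeed, $k+1$ contractions of $V_{k+1}$ join two paired legs and give a factor $N$. The other $2k(k+1)$ contractions do not.

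Let $V^\alpha$ be the effective interaction obtained by integrating out the covariance $\int_{\alpha_0}^\alpha e^{-u(q^2+m^2)}du$. Polchinski's equation [17], [18, §2.2] reads

$$\partial_\alpha V=L_cV+Q_c(V,V),\qquad c(q)=e^{-\alpha(q^2+m^2)}.\tag{2}$$

The functional $V^\infty$ generates, up to sign, the connected functions amputated by free propagators.

Write $L,Q$ for $L_c,Q_c$ with $c=e^{-q^2}$. Put $\alpha=e^t$ and $V_k^\alpha(p)=\alpha^{k-2}U_k(t;\sqrt\alpha\,p)$. Then (2) becomes

$$(\partial_t+D)U=e^{-\tau}\big(LU+Q(U,U)\big),\qquad \tau=m^2e^t,\qquad D=k-2+\tfrac12\,p\cdot\partial_p .\tag{3}$$

**Lemma 4.** Suppose $c$ and its derivatives up to order 6 are $O(e^{-q^2/2})$. Then

$$\|(L_cV)_k\|\le C(1+|\varepsilon|k)(k+1)\|V_{k+1}\|,\qquad \|Q_c(V_{k_1},V'_{k_2})\|\le Ck_1k_2\|V_{k_1}\|\,\|V'_{k_2}\| .\tag{4}$$

*Proof.* In $Q_c$, the momentum $q$ equals minus the sum of the first group of external momenta, and also the sum of the second group. So the linear maps from $\mathbb P_k$ to the arguments of the three factors have norm at most 1. Leibniz's rule gives at most $3^6$ terms. In both formulas the weights combine to $e^{|p|+2|q|}$, and the Gaussian absorbs $e^{2|q|}$. ∎

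For $0<s\le1$ put $(s^Df)(p)=s^{k-2}f(\sqrt s\,p)$. Clearly

$$\|s^Df\|\le s^{k-2}\|f\| .\tag{5}$$

For $d=-1,0,1$, let $\pi_df$ be the Taylor term of $f\in E_k$ of degree $2(d+2-k)$, taken to be zero if this degree is negative. Then $s^D\pi_d=s^d\pi_d$. The range of $\pi_{-1}$ is spanned by $e_m=1\in E_1$. The range of $\pi_0$ is spanned by $e_z=p_1^2\in E_1$ and $e_g=1\in E_2$. The range of $\pi_1$ consists of the operators of dimension six.

With $\pi'=1-\pi_{-1}-\pi_0-\pi_1$ we have

$$\|s^D\pi'f\|\le Cs^2\|f\| .\tag{6}$$

For $k\ge4$ or $s\ge1/4$ this follows from (5). Otherwise, since $f$ is even, $\pi'f$ vanishes to order $8-2k$ at the origin. Taylor's formula bounds the derivatives of $(\pi'f)(\sqrt s\,p)$ up to order 6 by $Cs^{4-k}(1+|p|)^6e^{|p|/2}\|f\|$. This gives (6).

The Mellin transform

$$R(w)=\sum_{d=-1}^{1}\frac{\pi_d}{d-w}+\int_0^1s^{-w-1}\,s^D\pi'\,ds\tag{7}$$

is therefore a meromorphic family of bounded operators for $\operatorname{Re}w<2$.

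**Lemma 5.** Let $\operatorname{Re}w<2$, with $w$ not a pole, and let $f,h\in E_k$. Then $(D-w)f=h$ if and only if $f=R(w)h$. If $\operatorname{Re}w<k-2$, then $\|R(w)\|\le(k-2-\operatorname{Re}w)^{-1}$ on $E_k$.

*Proof.* The identity $Ds^D=s\partial_ss^D$ gives $(D-w)R(w)h=h$. If $(D-w)f=0$, then $s^Df=s^wf$. This forces $\pi_df=0$ for each $d$, and $\pi'f=0$ by (6). For $\operatorname{Re}w<k-2$ we have $R(w)=\int_0^1s^{-w-1}s^Dds$, so (5) gives the bound. ∎

## 3. The renormalized trajectory

We look for solutions of (3) that depend on $t$ only through a coupling $a$ and two mass variables $x=(\tau,\mu)$. These variables flow along the vector field

$$\mathcal V=(-a^2+\nu a^3)\partial_a+x\cdot\partial_x+l(a,x)\,\partial_\mu,\qquad l=\sum_{i=1}^{n_0}a^il_i(x),$$

where the $l_i$ are linear forms. Write $U=\sum a^nU_{n,j}(x)$, with $U_{n,j}$ homogeneous of degree $j$ in $x$ and with components $U_{n,j,k}$ in $E_k$. The norm of a polynomial in $x$ is the sum of the norms of its coefficients.

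**Proposition 6.** There exist $\nu$, $l$ and $U$, with coefficients bounded and holomorphic in $\varepsilon$, such that

$$(\mathcal V+D)U=e^{-\tau}\big(LU+Q(U,U)\big)\tag{8}$$

and the following hold.

1. $U_{0,0}=0$, and $U_{n,j,k}=0$ for $k>n+1$.
2. At $\mu=0$ we have $U=O(a)$, and the $E_2$-component of $U$ is $(a/b)e_g+O(a^2)$.
3. $(j+k)\|U_{n,j,k}\|\le K^{n+j}\,n!/(k-1)!$.

*Proof.* Equation (8) says that $(D+j-L)U_{n,j}=F_{n,j}$, where

$$F=(e^{-\tau}-1)LU+e^{-\tau}Q(U,U)+(a^2-\nu a^3)\partial_aU-l\,\partial_\mu U .$$

Set $U_{0,0}=0$. Then $F_{n,j}$ involves only those $U_{n',j'}$ with $n'\le n$, $j'\le j$ and $(n',j')\ne(n,j)$. Property 1 will be preserved at each step, since $L$ lowers $k$ and $k-1$ is additive under $Q$.

*Step 1: the linear problem.* In degree $j$ use the norms

$$[F]=\sum_k\Lambda^{k-1}(k-1)!\,\|F_k\|,\qquad [F]_+=\sum_k(j+k)\Lambda^{k-1}(k-1)!\,\|F_k\| .$$

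Put $\pi_{-j}=0$ for $j\ge2$. Let $R_j$ be (7) at $w=-j$ with the term $d=-j$ omitted, so that $(D+j)R_j=1-\pi_{-j}$.

Lemmas 4 and 5 give $[R_jF]_+\le C[F]$ and $[LF]\le C\Lambda^{-1}[F]_+$, with $C$ independent of $\Lambda$. Fix $\Lambda\ge1$ so that $LR_j$ has norm at most $1/2$, and define

$$\mathsf G_j=R_j(1-LR_j)^{-1},\qquad \Pi_j=\pi_{-j}(1-LR_j)^{-1}.$$

Then $(D+j-L)\mathsf G_j=1-\Pi_j$ and $[\mathsf G_jF]_++[\Pi_jF]\le C[F]$.

We have $Le_g=\kappa e_m$ with $\kappa=(1+2\varepsilon)/8\pi^2$. Put $\bar e_g=e_g-\kappa e_m$, $\bar e_z=e_z$ and $\bar e_m=e_m$, and extend linearly. For $u$ in the range of $\pi_{-j}$ we have $(D+j-L)\bar u=0$ and $\Pi_j\bar u=u$. Hence

$$U_{n,j}=\bar u+\mathsf G_jF_{n,j}$$

solves the equation for any such $u$, provided $\Pi_jF_{n,j}=0$.

If $k_i-1\le n_i$, then $\binom{k_1+k_2-2}{k_1-1}\le\binom{n_1+n_2}{n_1}$. So for $Y_i$ with components only in $k\le n_i+1$, (4) gives

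$$\frac{[Q(Y_1,Y_2)]}{(n_1+n_2)!}\le C\,\frac{[Y_1]_+}{n_1!}\,\frac{[Y_2]_+}{n_2!}.\tag{9}$$

*Step 2: a one-loop computation.* We claim that, for some polynomial $b'(\varepsilon)$,

$$\Pi_0Q(e_z,e_z)=\Pi_0Q(\bar e_g,e_z)=0,\qquad \Pi_0Q(\bar e_g,\bar e_g)=-b\,e_g+b'e_z .\tag{10}$$

First, $Q(e_z,e_z)=-2p_1^4e^{-p_1^2}$ lies in $E_1$ and is killed by $\pi_0$.

Next, $Q(\bar e_g,e_z)$ has components $2\kappa p_1^2e^{-p_1^2}\in E_1$ and $-\sum_ip_i^2e^{-p_i^2}\in E_2$. The operator $LR_0$ maps the second to $-2\kappa(1-e^{-p_1^2})$ plus a constant. The $p_1^2$ terms cancel, and the second component vanishes at $p=0$.

Finally, $Q(\bar e_g,\bar e_g)$ has $E_2$-component $2\kappa\sum_ie^{-p_i^2}$, which equals $8\kappa$ at $p=0$. Its $E_3$-component is $-8\,\mathrm{Sym}\,e^{-(p_1+p_2+p_3)^2}$. On this component $R_0$ replaces the Gaussian by $\chi(q)=\int_0^1e^{-sq^2}ds$.

Now apply $L$ at $p=0$. Contractions within $\{1,2,3\}$ or within $\{4,5,6\}$ give $-8\kappa$. The nine contractions between these two sets give

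$$-8(1+8\varepsilon)\int_qe^{-q^2}\chi(q)=-\frac{8(1+8\varepsilon)}{32\pi^2}=-b .$$

This proves (10).

*Step 3: degree $j=0$.* Drop the index $j$ and write $U_n=\bar u_n+\mathsf G_0F_n$. Here $F_1=0$, and for $n\ge2$

$$F_n=(n-1)U_{n-1}-\nu(n-2)U_{n-2}+\sum_{n_1+n_2=n}Q(U_{n_1},U_{n_2}).$$

By (10), the choice $u_1=e_g/b-b'e_z/b^2$ gives $\Pi_0F_2=0$. The map $\mathsf Mu=2\Pi_0Q(\bar u_1,\bar u)$ satisfies $\mathsf Mu_1=-2u_1$ and $\mathsf Me_z=0$.

For $n\ge2$, the condition $\Pi_0F_{n+1}=0$ reads

$$(n+\mathsf M)u_n=-\Pi_0\tilde F_{n+1},$$

where $\tilde F_{n+1}$ is $F_{n+1}$ with $U_n$ replaced by $\mathsf G_0F_n$. For $n=2$ the right side is $\nu u_1$ plus known terms, so we can solve for $\nu$ and $u_2\in\mathbb Ce_z$. For $n\ge3$ the matrix $n+\mathsf M$ has an inverse of norm $O(1/n)$.

Put $v_n=\sup_\varepsilon[U_n]_+/n!$. The factor $1/n$ compensates the shift from $n!$ to $(n+1)!$. So (9) gives, for $n\ge3$,

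$$v_n\le C\Big(v_{n-1}+v_{n-2}+\sum_{n_1+n_2=n}v_{n_1}v_{n_2}+\sum_{\substack{n_1+n_2=n+1\\ n_1,n_2\ge2}}v_{n_1}v_{n_2}\Big).$$

Write $\ll$ for coefficientwise inequality. The series $w=\sum_{n\ge2}v_na^{n-1}$ satisfies

$$w\ll v_2a+C\{(a+a^2)(v_1+w)+a(v_1+w)^2+w^2\}.$$

By the implicit function theorem, the corresponding equation has an analytic solution vanishing at $0$. This solution majorizes $w$, so $v_n\le K^n$.

*Step 4: degree $j=1$.* Write $U_{n,1}=u_n'(x)e_m+\mathsf G_1F_{n,1}$, with $u'_n$ a linear form and $u'_0=\mu$. The condition $\Pi_1F_{1,1}=0$ determines $l_1$.

Define $\gamma$ by $2\Pi_1Q(U_{1,0},e_m)=\gamma e_m$. For $n\ge1$, the condition $\Pi_1F_{n+1,1}=0$ reads

$$\big((n+\gamma-l_1\partial_\mu)u_n'-l_{n+1}\big)e_m=-\Pi_1\tilde F_{n+1,1}.$$

Here $\tilde F_{n+1,1}$ is $F_{n+1,1}$ with $u_n'$ and $l_{n+1}$ set to zero.

Choose $n_0\ge2$ larger than twice the norm of $\gamma-l_1\partial_\mu$ on linear forms, for all $\varepsilon$. For $1\le n<n_0$, put $u_n'=0$ and solve for $l_{n+1}$. For $n\ge n_0$, put $l_{n+1}=0$ and solve for $u'_n$, using an inverse of norm at most $2/n$.

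Put $v'_n=\sup_\varepsilon[U_{n,1}]_+/n!$. The recursion is linear in the $U_{n,1}$, so (9) and Step 3 give

$$v_n'\le K^{n+1}+\sum_{i<n}K^{n-i}v_i' .$$

Hence $v_n'$ grows at most exponentially.

*Step 5: degrees $j\ge2$.* Put $U_{n,j}=\mathsf G_jF_{n,j}$. Let $v(a,z)=\sum\sup_\varepsilon[U_{n,j}]_+\,a^nz^j/n!$, and let $v_*$ be its part with $j\le1$, which converges. Since $[l_i\partial_\mu Y]\le C[Y]_+$, (9) gives

$$v\ll v_*+C\{(e^z-1+a+\dots+a^{n_0})\,v+e^zv^2\}.$$

The implicit function theorem again gives an analytic majorant. This proves property 3.

At $\mu=0$ the recursion gives $U_{0,j}=0$ for all $j$. At order $a$, the $E_2$-component of (8) then reads $(D+j)U_{1,j,2}=0$ at $\mu=0$. So this component vanishes for $j\ge1$, which proves property 2. ∎

## 4. Continuation in the Borel plane

Write $U=U^0(x)+W$, where $U^0=U|_{a=0}$ takes values in $E_1$. Then $W_1=O(a)$, and $W_k=O(a^{k-1})$ for $k\ge2$.

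For a power series $f=\sum_jf_j(x)$ with values in $E_k$, put

$$\|f\|=\sum_j\rho^j\|f_j\|,\qquad \|f\|_+=\sum_j(j+k)\rho^j\|f_j\| .$$

By Proposition 6, $\|U^0\|_+=O(\rho)$. Let $\mathcal P=2e^{-\tau}Q(U^0,\cdot)$. We fix $\rho\le1/(2K)$ so small that $\|\mathcal Pf\|\le\frac1{16}\|f\|_+$ for all $k$.

Let $\mathcal R^0(\xi)$ act on degree $j$ as $R(\xi-j)$. For $|\xi|<3/2$ and $j+k\ge4$, Lemma 5 bounds its norm from $\|\cdot\|$ to $\|\cdot\|_+$ by $(j+k)/(j+k-\frac72)\le8$. Define

$$\mathcal R(\xi)=\sum_{i\ge0}(\mathcal R^0\mathcal P)^i\mathcal R^0=(D+x\cdot\partial_x-\mathcal P-\xi)^{-1}.$$

For $k\ge4$ its norm is at most 16. Since $\mathcal P$ raises $j$, at most three factors $\mathcal R^0$ in each term can act in degrees with $j+k\le3$. So for $k\le3$ the series also converges, locally uniformly on $\Delta_{3/2}\setminus\{-1,0,1\}$.

The Borel transform of (8) is

$$\hat W=\mathcal R(\xi)\Big[e^{-\tau}L\hat W+e^{-\tau}\!\int_0^\xi Q\big(\hat W(\xi-\zeta),\hat W(\zeta)\big)d\zeta-\nu\int_0^\xi\zeta\hat W(\zeta)\,d\zeta-\hat l*\partial_\mu\hat W-\hat l\,\partial_\mu U^0\Big].\tag{11}$$

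We use the following form of the convolution. Let $H$ be an $r$-window, fix $\xi_*\in H\cap\Delta_r$, and let $f,h$ be holomorphic on $\Delta_r\cup H$. Then $f*h$ continues to $H$ as

$$f*h(\xi)=\int_{\xi_*}^{\xi}\big[f(\zeta)h(\xi-\zeta)+f(\xi-\zeta)h(\zeta)\big]d\zeta+\int_{\xi-\xi_*}^{\xi_*}f(\zeta)h(\xi-\zeta)\,d\zeta,\tag{12}$$

with straight paths. For $\xi\in H\cap\Delta_r$ this follows by splitting the path at $\xi-\xi_*$ and $\xi_*$.

For all $\xi\in H$, the point $\xi-\zeta$ lies in $\Delta_r$ in the first integral, and both arguments lie in $\Delta_r$ in the second. So (12) is holomorphic on $H$, and the values on $H$ enter it linearly.

**Proposition 7.** There are $\varepsilon_1,K>0$ with the following property. For $|\varepsilon|\le\varepsilon_1$ and every $\frac78$-window $H$, each $\hat W_k$ extends holomorphically to $\Delta_{7/8}\cup H$, and

$$\|\hat W_k\|_+\le\frac{K^k}{k!}\ \text{ on }\Delta_{7/8},\qquad \|\hat W_k\|_+\le M_H\frac{K^k}{k!}\ \text{ on }H .$$

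Only $M_H$ depends on $H$. The extension is holomorphic in $\varepsilon$.

*Proof.* By Proposition 6, the bound $\|\hat W_k\|_+\le K^k/k!$ holds on some disc $\Delta_r$. Assume that it holds on $\Delta_r$, with $r\le7/8$, for $\varepsilon$ in some disc. We extend it to every $r$-window $H$, with a new $K$ and a new disc in $\varepsilon$ that do not depend on $H$.

*A linear equation.* By (12), equation (11) on $H$ is the following linear equation for an unknown $Y$:

$$Y=\mathcal R\,\big[e^{-\tau}LY+J+\mathcal KY\big],\tag{13}$$

$$\mathcal KY(\xi)=\int_{\xi_*}^\xi\Big[2e^{-\tau}Q\big(\hat W(\xi-\zeta),\cdot\big)-\nu\zeta-\hat l(\xi-\zeta)\partial_\mu\Big]Y(\zeta)\,d\zeta .$$

The source $J$ collects the remaining terms, which involve $\hat W$ only on $\Delta_r$.

There is a $K_1\ge K$, independent of $H$, with the following three properties.

- $\|J_k\|\le K_1^k/k!$. This uses $\sum_{k_1+k_2=k+1}1/(k_1!k_2!)\le2^{k+1}/(k+1)!$.
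- The part of the kernel of $\mathcal K$ that preserves $k$ has norm at most $K_1$, from $\|\cdot\|_+$ to $\|\cdot\|$.
- The part that raises $k$ by $i\ge1$ has norm at most $K_1^i|\xi-\zeta|^{i-1}/(i-1)!$. This follows from Schwarz's lemma, since $\hat W_{i+1}(\xi)=O(\xi^{i-1})$.

*Weights.* Put $A=201K_1$ and $s=|\xi-\xi_*|<1$. For a parameter $\sigma\ge200K_1$, let

$$\omega_k(s)=e^{\sigma s}\frac{A^k(1+s)^k}{k!},\qquad |Y_k|=\sup_H\frac{\|Y_k\|}{\omega_k},\qquad |Y|=\sum_k|Y_k| .$$

Define $|\cdot|_+$ in the same way from $\|\cdot\|_+$. We work in the Banach spaces of sequences of holomorphic functions on $H$ with these norms. Note that $|J|\le1$.

*The loop term.* Since $\omega_{k+1}/\omega_k\le2A/(k+1)$, (4) gives

$$|e^{-\tau}(LY)_k|\le CA\,(k^{-1}+|\varepsilon|)\,|Y_{k+1}|_+ .$$

Choose $k_0\ge4$ and shrink the disc in $\varepsilon$ so that this coefficient is at most $1/32$ for $k\ge k_0$. This is the only new restriction on $\varepsilon$, and it does not involve $H$.

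For given $F$, consider the equation $Y=\mathcal R[e^{-\tau}LY+F]$. Its components with $k\ge k_0$ form a closed system, which is a contraction with factor $1/2$. The other components follow by a finite downward recursion. So there is a unique solution $Y=\mathcal IF$ of finite norm, and

$$\sum_{k\ge k_0}|Y_k|_+\le32\,|F|,\qquad \sum_{k<k_0}|Y_k|_+\le C_H|F| .\tag{14}$$

The constant $C_H$ does not depend on $\sigma$, because the ratios $\omega_{k+1}/\omega_k$ do not.

*The integral term.* For $i\ge1$,

$$\int_0^s\frac{(s-u)^{i-1}}{(i-1)!}\,\omega_k(u)\,du\le A^{-i}\,\omega_{k+i}(s)\,\min\Big\{1,\frac{(k+i)!}{\sigma^ik!}\Big\}.$$

For the first bound, replace $e^{\sigma u}$ by $e^{\sigma s}$ and extend the integral to $[-1,s]$. For the second, use $\omega_k(u)\le e^{-\sigma(s-u)}\omega_k(s)$. Therefore

$$|\mathcal KY|\le\sum_k\vartheta_k|Y_k|_+,\qquad \vartheta_k=\frac{K_1}{\sigma}+\sum_{i\ge1}201^{-i}\min\Big\{1,\frac{(k+i)!}{\sigma^ik!}\Big\}.$$

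We have $\vartheta_k\le1/100$ for all $k$, and $\vartheta_k\to0$ as $\sigma\to\infty$ for each fixed $k$. By (14),

$$\|\mathcal K\mathcal I\|\le0.32+C_H\max_{k<k_0}\vartheta_k\le\tfrac12$$

once $\sigma$ is large enough, depending on $H$.

So (13) has the unique solution $Y=\mathcal I(1-\mathcal K\mathcal I)^{-1}J$ of finite norm. It satisfies $\|Y_k\|_+\le M_H(2A)^k/k!$, and it is holomorphic in $\varepsilon$ by uniform convergence.

The set $H\cap\Delta_r$ is itself a window containing $\xi_*$. On it, $\hat W$ has finite norm and solves (13). By uniqueness $Y=\hat W$ there, so $Y$ is the required continuation.

*Enlarging the disc.* Suppose $r<7/8$, and let $r'=\min(3r/2,7/8)$. For small $\delta$ the sets

$$\{\xi:\ |\xi|<r',\ |\arg\xi-\psi|<\delta,\ \operatorname{Re}(e^{-i\psi}\xi)>0.9\,r\}\tag{15}$$

are $r$-windows. Finitely many of them, together with $\Delta_r$, cover $\Delta_{r'}$. The continuations agree on overlaps because they are radial. Absorbing finitely many constants $M_H$ into $K$ gives the hypothesis on $\Delta_{r'}$.

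After finitely many steps we reach $r=7/8$. One further application of the argument completes the proof. ∎

## 5. The infrared integration and changes of parameters

Fix an $r$-window $H$, a point $\xi_*\in H\cap\Delta_r$, and $0<\eta\le1$. For a series $f=O(a^n)$ with $n\ge1$, put

$$\mathsf i_n(f)=\sup_{\Delta_r}\frac{(n-1)!\,\|\hat f(\xi)\|}{|\xi|^{n-1}},\qquad \mathsf o_n(f)=\sup_H\frac{(n-1)!\,\|\hat f(\xi)\|}{(4+|\xi-\xi_*|)^{n-1}},\qquad \|f\|_n=\mathsf i_n(f)+\eta\,\mathsf o_n(f).$$

On $\Delta_r\cup H$ we then have

$$\|\hat f\|\le\eta^{-1}\|f\|_n\,\frac{5^{n-1}}{(n-1)!}.\tag{16}$$

**Lemma 8.** For any bilinear product of norm at most 1, $\|fh\|_{n+n'}\le2\|f\|_n\|h\|_{n'}$.

*Proof.* Euler's beta integral gives $\mathsf i(fh)\le\mathsf i(f)\mathsf i(h)$. It also shows that the first integral in (12) contributes at most $\mathsf o(f)\mathsf i(h)+\mathsf i(f)\mathsf o(h)$ to $\mathsf o(fh)$. The second integral contributes at most $\mathsf i(f)\mathsf i(h)$, because its path has length at most 2 and

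$$\frac{2}{(n-1)!\,(n'-1)!}\le\frac{4^{n+n'-1}}{(n+n'-1)!}.$$

Adding these bounds gives the result. ∎

Put $\tau_0=\rho/2$, and let $\tau$ range over the complex disc $|\tau-\tau_0|<\rho/4$. At $\alpha=1$, with squared mass $\tau$, the covariance still to be integrated out is $c_\tau(q)=e^{-q^2-\tau}/(q^2+\tau)$. It satisfies the hypothesis of Lemma 4 uniformly in $\tau$.

Define a formal series $V(s)$, $0\le s\le1$, by

$$\partial_sV=L_{c_\tau}V+Q_{c_\tau}(V,V),\qquad V(0)=U|_{\mu=0}=W|_{\mu=0}.\tag{17}$$

**Proposition 9.** There is an $\varepsilon_0>0$ such that every $V_k(1)$ is admissible, with parameters $\tau$ and $|\varepsilon|<\varepsilon_0$.

*Proof.* Take $r=7/8$ and $\eta=\min(1,1/M_H)$. Write $V=\sum_{n\ge1}V^{[n]}$, where

$$\partial_sV^{[n]}=L_{c_\tau}V^{[n]}+\sum_{n_1+n_2=n}Q_{c_\tau}(V^{[n_1]},V^{[n_2]}).$$

The initial values are $V^{[1]}(0)=W_1+W_2$ and $V^{[n]}(0)=W_{n+1}$ for $n\ge2$, all at $\mu=0$. Each $V^{[n]}$ is $O(a^n)$ and has components only for $k\le n+1$.

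Put

$$w_{n,k}=k\sup_se^{-ns}\|V_k^{[n]}(s)\|_n,\qquad w^0_{n,k}=k\|V_k^{[n]}(0)\|_n .$$

Proposition 7 and Schwarz's lemma give $\sum_kw^0_{n,k}\le K^n$, with $K$ independent of $H$.

Integrating $e^{ns}$ gains a factor $1/n\le2/k$. So (4) and Lemma 8 give

$$w_{n,k}\le w^0_{n,k}+C(1+|\varepsilon|k)\,w_{n,k+1}+C\sum_{\substack{n_1+n_2=n\\k_1+k_2=k+1}}w_{n_1,k_1}w_{n_2,k_2},$$

with $C\ge1$ independent of $H$.

Fix $\bar n$. Put $\Theta=2C(1+|\varepsilon|\bar n)$ and $w_n=\Theta^{-n}\sum_k\Theta^{k-1}w_{n,k}$. For $n\le\bar n$ the loop term contributes at most $w_n/2$. Hence

$$w_n\le2K^n+2C\sum_{n_1+n_2=n}w_{n_1}w_{n_2}.$$

This recursion has an algebraic majorant, so $w_n\le K_2^n$ with $K_2$ independent of $\bar n$ and $H$. Taking $\bar n=n$ gives

$$\|V_k^{[n]}(1)\|_n\le\big(K_3(1+|\varepsilon|n)\big)^n .$$

By (16), $\sum_n\hat V_k^{[n]}(1)$ converges uniformly on $\Delta_{7/8}\cup H$, locally uniformly for $5eK_3|\varepsilon|<1$. Take $\varepsilon_0=\min\big(\varepsilon_1,1/(5eK_3)\big)$. ∎

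**Lemma 10.** Admissible series with values in a commutative Banach algebra form a ring. Admissibility is preserved by:

1. the operator $T$, and division by $a$ of a series without constant term;
2. taking the reciprocal of a series with invertible constant term;
3. substituting the solution $\tau(a)$ of $\tau+\varphi(a,\tau)=\tau_0$, where $\varphi=O(a)$ is scalar and admissible;
4. substituting the inverse $a(y)$ of a scalar admissible series $y=a+O(a^2)$.

*Proof.* It suffices to prove locally uniform convergence. So we shrink $\Delta_{7/8}$, $H$ and the parameter domain slightly, which makes all the given Borel transforms bounded. Constants in this proof may depend on these choices.

Products are covered by (12). The operations in item 1 act on Borel transforms as multiplication by $\xi$ and as $\partial_\xi$.

Let the $f_i$ be taken from a fixed finite set of admissible series without constant term. By Lemma 8 and (16),

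$$\|\widehat{f_1\cdots f_n}\|\le\frac{C^n}{(n-1)!}.\tag{18}$$

The geometric series now gives item 2.

For item 3, use Lagrange's formula

$$f(a,\tau(a))=\Big[f+\sum_{n\ge1}\frac{(-1)^n}{n!}\,\partial_\tau^{n-1}(\varphi^n\partial_\tau f)\Big]_{\tau=\tau_0}.$$

Its Borel transform converges by (18) and Cauchy's estimates.

For item 4, the series $h=1/y-1/a$ is admissible by items 1 and 2. Lagrange's formula in the variable $1/a$ gives

$$f(a(y))=\Big[f+\sum_{n\ge1}\frac1{n!}\,T^{n-1}(h^n\,Tf)\Big]_{a=y}.$$

By (18) and the binomial theorem, the Borel transform of $h^nTf$ is at most $C^n$. Each $T$ contributes a factor $|\xi|<3/2$, so the sum converges. ∎

## 6. Proof of Theorem 2

### 6.1 Removing the cutoff

We first show that $V(1)$ is the limit of cutoff theories with local counterterms. Take $\varepsilon=1/N$ and $\tau$ real.

Consider the integral curve of $\mathcal V$ that passes through $(a,\tau,0)$ at $t=0$. Along it $\tau(t)=\tau e^t$. Both $a(t)$ and $e^{-t}\mu(t)$ are series in $a$ without constant term, with coefficients polynomial in $t$.

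Substituting this curve in $U$ gives a solution $U(t)=O(a)$ of (3) for $t\le0$, with squared mass $\tau$. Its coefficients grow at most polynomially in $|t|$.

Let $\pi_+=\pi_1+\pi'$. For $t_0<0$, define $X$ on $[t_0,0]$ by

$$X(t)=e^{(t_0-t)D}\pi_+U(t_0)+\int_{t_0}^te^{(u-t)D}\pi_+\Phi(u)\,du-\int_t^0e^{(u-t)D}(1-\pi_+)\Phi(u)\,du,$$

where $\Phi(u)=e^{-\tau e^u}\big(LX+Q(X,2U-X)\big)$. This determines the coefficients $X_{n,k}$ recursively, upward in $n\ge1$ and downward in $k\le n+1$.

By (6), $\|e^{(u-t)D}\pi_+\|\le Ce^{u-t}$ for $u\le t$. On the range of $1-\pi_+$ the eigenvalues of $D$ are $-1$ and $0$, so $e^{(u-t)D}(1-\pi_+)$ is uniformly bounded for $u\ge t$. Induction in the same order gives

$$\|X_{n,k}(t)\|\le C_n(1+|t_0|)^{C_n}e^{t_0-t}.$$

The series $U-X$ solves (3), and its value at $t_0$ lies in the span of $e_m,e_z,e_g$. So it is the effective interaction of a theory with cutoff $\alpha_0=e^{t_0}$ and a bare interaction of the form

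$$\int u_0\,\phi^2+z_0\,(\partial\phi)^2+\frac{g_0}{N}(\phi^2)^2,\qquad u_0,z_0,g_0=O(a).\tag{19}$$

Its value at $t=0$ tends to $U(0)$ as $t_0\to-\infty$. Equation (17) integrates out the remaining covariance. Hence $V(1)$ is the coefficientwise limit of $V^\infty$ for these cutoff theories.

### 6.2 Passing to the BPHZ parameters

We quote the standard theorem that two renormalizations differ by a finite change of mass, coupling and field normalization [19], [20, Ch. 7].

> **Finite renormalization.** Suppose that the connected functions of the cutoff theories (19) converge coefficientwise. Define series $Z$, $M^2$, $g_R$ from the limiting 1PI functions by
> $$\Gamma_{11}(p)=Z\big(M^2+p^2+O(p^4)\big),\qquad \Gamma_{1122}(0)=8Z^2g_R/N .$$
> Then the limiting connected $2k$-point function is $Z^{-k}$ times the BPHZ function with $m^2=M^2$ and $g=g_R$, re-expanded in $a$.

Let $G(p)=1/(p^2+\tau)$ and $V=V(1)$. In our case

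$$\Gamma_{11}=(G-2G^2V_1)^{-1},\qquad Z^2g_R=V_2(0)\,\big(G(0)\Gamma_{11}(0)\big)^4 .$$

For $k\ge2$ the connected kernels are $-V_k\prod_iG(p_i)$.

By Proposition 9 and Lemma 10, all these series are admissible. So are

$$Z=1+O(a),\qquad M^2=\tau+O(a),\qquad y=bg_R=a+O(a^2).$$

Thus $\mathcal S_k$, evaluated at $m^2=M^2(a,\tau)$ and $y=y(a,\tau)$, equals an admissible series in $a$.

This identity of kernels holds for $\varepsilon=1/N$ with $N$ large, since a functional (1) determines its $k$-th kernel when $N\ge k$. By the identity theorem, it holds coefficientwise for complex $\varepsilon$ and $\tau$.

Now use item 3 of Lemma 10 to impose $M^2=\tau_0$, and item 4 to express $a$ through $y$. This proves Theorem 2 for $m^2=\tau_0$. Other masses follow by scaling the momenta. ∎

## 7. The renormalon

### 7.1 Continuation around $\xi=1$

Let $f$ be admissible. The windows (15) with $r=7/8$ and any $r'<1$ show that $\hat f$ is holomorphic in $\Delta_1$.

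Each of the half-discs

$$H^\pm=\{1+se^{\pm i\psi}:\ 0<s<\tfrac14,\ -\tfrac\pi4<\psi<\tfrac{3\pi}4\}$$

meets $\Delta_{7/8}$ and is an increasing union of windows. So $\hat f$ has continuations $\hat f^\pm$ to $H^\pm$. The two half-discs overlap in a sector containing the interval $(1,5/4)$. Together with $\Delta_1$ they cover $0<|\xi-1|<1/4$.

If $\hat f$ is holomorphic at 1, or has a single-valued isolated singularity there, then $\hat f^+=\hat f^-$ on the part of this sector near 1. By the identity theorem they then agree on the whole sector.

*Proof of Corollary 3.* Suppose $\hat{\mathcal S}_k$ is holomorphic at 1 for infinitely many $N$. These values $\varepsilon=1/N$ accumulate at $0$. So $\hat{\mathcal S}_k^+=\hat{\mathcal S}_k^-$ on the sector for all $|\varepsilon|<\varepsilon_0$.

Thus $\hat{\mathcal S}_k$ has a Laurent series at 1 with coefficients holomorphic in $\varepsilon$. The coefficients of negative powers vanish at the same values of $\varepsilon$, hence identically. So every coefficient of the $\varepsilon$-expansion is holomorphic at 1. ∎

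### 7.2 The first order in $1/N$

Set $m=1$ and $G(q)=1/(q^2+1)$. Put

$$\Psi(p;y)=\frac{bN}{8}\,\Gamma_{1122}(p,-p,0,0),\qquad\text{so that}\qquad \hat\Psi(\xi)=B(2\xi/\beta_0).$$

The 1PI four-point function is minus the connected one divided by four full propagators. So $\Psi$ is admissible with values in $C^2(|p|\le P)$, by Theorem 2 and Lemma 10. Since $\Psi(0;y)=y$, it suffices to compute $\Psi(p)-\Psi(0)$.

We use the usual large-$N$ counting [21]. Draw each vertex as an edge of weight $-8g/N$ joining two index lines, and regard the index lines as nodes. Each closed line gives a factor $N$. There are two open lines: line I has external momenta $\pm p$, and line II has zero external momenta. A diagram whose graph of nodes and edges has $h$ independent cycles contributes to $N\Gamma_{1122}$ at order $\varepsilon^h$.

Diagrams with tadpoles vanish after subtraction. Diagrams in which node I has degree one do not depend on $p$. This leaves nothing at $h=0$. At $h=1$ the remaining 1PI diagrams have node I on the cycle, and they form three families:

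- (a) line II is joined by a chain to line I, between the two ends of the cycle;
- (b) line II lies on the cycle, in either orientation;
- (c) line II is joined by a chain to a closed line of the cycle, which becomes a triangle.

All other closed lines are bubbles.

A divergent subgraph that contains both entry points of $\pm p$ has a counterterm whose contribution is independent of $p$. Every other divergent subgraph is a piece of a bubble chain. So in the difference $\Psi(p)-\Psi(0)$, the subtractions only renormalize the bubbles.

At this order $y=g/4\pi^2$. A renormalized chain with momentum $q$ sums to $-(8g/N)/(1-y\ell(q))$, and the triangle equals $N\theta(q)/32\pi^2$, where

$$\ell(q)=\int_0^1\log\big(1+u(1-u)q^2\big)du,\qquad \theta(q)=\int_0^1\frac{du}{1+u(1-u)q^2}.$$

Note that $\ell(0)=0$. The diagrams sum to $-\Gamma_{1122}$, so $\Psi=y+\varepsilon\Psi_1+O(\varepsilon^2)$ with

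$$\Psi_1=-32\pi^2y^2\int_q\left[\frac{G(p+q)^2-G(q)^2}{1-y\ell(q)}+\frac{\big(2G(q)-y\theta(q)\big)\big(G(p+q)-G(q)\big)}{(1-y\ell(q))^2}\right].$$

The integral converges absolutely at each order in $y$.

For $i=1,2$, let $A_i(q)$ be the angular average of $G(p+q)^i-G(q)^i$. Taking the Borel transform and differentiating gives

$$\hat\Psi_1'(\xi)=-32\pi^2\int_qe^{\xi\ell}\Big\{A_2+\big[2(1+\xi\ell)G-\xi\theta\big]A_1\Big\}.$$

In four dimensions $|q|^{-2}$ is harmonic and $\nabla^2|q|^{-4}=8|q|^{-6}$. Averaging Taylor's formula over the direction of $p$ therefore gives, as $q\to\infty$,

$$A_1=O(|q|^{-6}),\qquad A_2=p^2|q|^{-6}+O(|q|^{-8}).$$

Also $\ell=\log q^2-2+O(|q|^{-2}\log|q|)$ and $\theta=O(|q|^{-2}\log|q|)$.

Hence, up to a function holomorphic in $\operatorname{Re}\xi<2$, $\hat\Psi_1'$ equals

$$-2p^2e^{-2\xi}\int_1^\infty s^{\xi-2}ds=\frac{2p^2e^{-2\xi}}{\xi-1}.$$

Integrating, we obtain

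$$\hat\Psi_1(\xi)=2e^{-2}p^2\log(1-\xi)+\text{a function holomorphic in }\operatorname{Re}\xi<2 .\tag{20}$$

### 7.3 Proof of Theorem 1

Fix $\xi\in(1,5/4)$, and put

$$\mathcal J(p,\varepsilon)=\hat\Psi^+(\xi)-\hat\Psi^-(\xi).$$

By admissibility, $\mathcal J$ is holomorphic in $|\varepsilon|<\varepsilon_0$ with values in $C^2(|p|\le P)$. Its Taylor coefficients in $\varepsilon$ are the jumps of the Taylor coefficients of $\hat\Psi$. By (20),

$$\mathcal J(p,\varepsilon)=-4\pi i\,e^{-2}p^2\,\varepsilon+\varepsilon^2\mathcal E(p,\varepsilon),$$

where $\mathcal E$ is bounded in $C^2$ for $|\varepsilon|\le\varepsilon_0/2$.

The function $\mathcal E$ is even in $p$. It vanishes at $p=0$, because $\Psi(0;y)=y$. So $|\mathcal E|\le C_{P,\xi}\,p^2$. This is the discontinuity formula of Theorem 1.

Now take $\xi=9/8$. For all $N\ge N_0(P)$ and $0<|p|\le P$, the jump $\mathcal J(p,1/N)$ is nonzero. By §7.1, $\hat\Psi$ has a branch point at $\xi=1$.

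Since $\hat\Psi$ is holomorphic in $\Delta_1$, its radius of convergence is exactly 1. The substitution $t=2\xi/\beta_0$ and the Cauchy–Hadamard formula give the remaining statements. ∎
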